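\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\C}{\mathbb{C}}\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cX}{\mathcal{X}}\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\cA}{\mathcal{A}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\n}{\mathfrak{n}}\newcommand{\m}{\mathfrak{m}}\newcommand{\N}{\mathrm{N}}
\newcommand{\rb}{\overline{\rho}}\newcommand{\tF}{\widetilde{F}}
\newcommand{\ord}{\operatorname{ord}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sym}{\operatorname{Sym}}\newcommand{\ach}{\widehat{\mathrm{ch}}}

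\begin{document}
\title{On the integral factorization of Petersson norms of quaternionic modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ichino and Prasanna conjectured that the Petersson norms of the integrally normalized Jacquet--Langlands transfers of a Hilbert newform factor, up to units, as products over places. We prove the $p$-part of this conjecture over every totally real field and in every even weight, for square-free level, under conditions on the size of $p$ and on the residual representation. We assume neither that $p$ splits nor that the form is ordinary. The integrality of a theta kernel gives one divisibility, and the arithmetic Riemann--Roch theorem turns it into an equality. As an application we obtain the $p$-part of the Bloch--Kato formula, with N\'eron periods, for symmetric squares of elliptic curves over totally real fields.
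\end{abstract}
\maketitle

\section{Introduction}
\subsection{Overview}
\subsubsection{Main result}
Prasanna \cite[Conjecture 4.2]{Pra08} and Ichino--Prasanna \cite[Conjectures A, B, C]{IP1} proposed an integral refinement of Shimura's period conjecture. We prove it at the primes described in Theorem \ref{main}.

Let $F$ be a totally real field of degree $d$, let $I$ be its set of real embeddings, and let $\tF\subset\R$ be its Galois closure. Fix a prime $p$ and an isomorphism $\iota:\C\simeq\overline{\Q}_p$. This gives a valuation $\ord$ on $\C$. We write $a\sim b$ if $a/b$ is algebraic and $\ord(a/b)=0$.

A \emph{newform} is a cuspidal Hilbert newform $f$ over $F$ with trivial central character, square-free level $\n$, and weight $k=(k_v)_{v\in I}$ with all $k_v\geq2$ even. Let $E\subset\R$ be a sufficiently large totally real number field containing $\tF$ and the Hecke eigenvalues. Let $\lambda$ be the prime of $E$ given by $\iota$, and $\cO$ the ring of integers of $E_\lambda$. We normalize the $\lambda$-adic representation $\rho_f$ of $G_F$ to have cyclotomic determinant. Each $v\in I$ gives a conjugate $\rho_f^v$, which we restrict to $G_{\tF}$. For $q\mid\n$, the \emph{Tamagawa exponent} $t_f(q)$ is the largest $t$ for which $\rho_f\bmod\lambda^t$ is unramified at $q$.

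For a quaternion algebra $B$ over $F$ ramified only at places dividing $\n\infty$, let $f_B$ be the integrally normalized transfer of $f$ to $B$ (\S\ref{shimura}).

\begin{thm}[Main Theorem]\label{main}
There is a constant $C(d)$, depending only on $d$, with the following property. Let $p>C(d)$, and let $f$ be a newform of weight $k$ and level $\n\neq(1)$ such that
\begin{enumerate}
\item $p\geq7$ is unramified in $F$ and prime to $\n$, and $p>1+\sum_vk_v$,
\item $\N q\not\equiv\pm1\pmod p$ for every prime $q\mid\n$,
\item the image of $\rb_f$ contains a conjugate of $\SL_2(\F_p)$, and
\item $\bigotimes_{v\in I}\rb_f^{\,v}$ is absolutely irreducible.
\end{enumerate}
Then there are positive real numbers $c_v$, for $v\mid\n\infty$, such that
\[
\langle f_B,f_B\rangle\ \sim\ \frac{\langle f,f\rangle}{\prod_{v\ \mathrm{ramified\ in}\ B}c_v}
\]
for every $B$ as above. For $q\mid\n$ we have $c_q\in E$ and $\ord_\lambda c_q=t_f(q)$.
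\end{thm}

We call a newform \emph{admissible} if it satisfies (1)--(4).

\begin{rem}
\begin{enumerate}
\item This is the $\lambda$-part of Conjectures A and B of \cite{IP1}. Our measures and metrics are normalized slightly differently; the resulting power of $\pi$ at each real place is absorbed by $c_v$.
\item Given (1) and (3), condition (4) holds if $\rb_f$ is ramified at a prime $q\mid\n$ whose residue characteristic splits completely in $F$ and lies below no other prime of $\n$. See the proof of Lemma \ref{aux}.
\item We do not obtain the whole conjecture. In particular we say nothing for $p\leq C(d)$ or for nontrivial central character, and (4) excludes base changes from proper subfields. The constant $C(d)$ comes from the elementary Lemma \ref{quadrature}.
\end{enumerate}
\end{rem}

\subsubsection{Our approach}
We divide $\langle f_B,f_B\rangle$ by the congruence number of $f_B$. The Tamagawa exponents account for the variation of the congruence numbers. A Hodge class and $p$-adic Hodge theory show that the quotient depends only on the set $\Sigma$ of real places at which $B$ splits. Call it $Q_\Sigma(f)$. The problem is then to prove that $Q_\Sigma(f)$ is multiplicative in $\Sigma$.

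For a partition $I=\Sigma_1\sqcup\Sigma_2\sqcup\Sigma_3$, the ratio $Q_I/(Q_{\Sigma_1}Q_{\Sigma_2}Q_{\Sigma_3})$ is the squared absolute value of a coefficient of an integral theta kernel. So its valuation is nonnegative. The reverse inequality amounts to the nonvanishing of a theta lift modulo $p$, and we reach it indirectly. We sum the valuations over all newforms of a suitable level. By the arithmetic Riemann--Roch theorem, in which the analytic torsions cancel, the sum is a polynomial in the weight. A relation among arithmetic Chern classes of Hodge bundles shows that a positive combination of values of this polynomial is zero. Hence every term vanishes.

\subsubsection{Applications}
For an elliptic curve over $F$ we identify the archimedean $c_v$ with N\'eron covolumes, as predicted by \cite[Conjecture C]{IP1}. We deduce the $p$-part of the Bloch--Kato formula for its symmetric square (Corollary \ref{BK}). Over $\Q$ that formula is due to Diamond--Flach--Guo \cite{DFG}. Over totally real fields, Dimitrov \cite{Dim09} proved a version with automorphic periods.

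\subsubsection{Related results}
Harris \cite{Har} proved the factorization up to $\overline{\Q}^\times$. For one form this leaves finitely many exceptional primes, but it does not locate them. For $F=\Q$, the case of elliptic curves follows from Ribet--Takahashi \cite{RT}, and Prasanna \cite{Pra06} proved the integrality of $\langle f,f\rangle/\langle f_B,f_B\rangle$ in higher weight. The variation of congruence ideals was determined by Pollack--Weston \cite{PW}, Kim--Ota \cite{KO} and B\"ockle--Khare--Manning \cite{BKM}. Kim and Ota deduce Prasanna's conjecture over $\Q$ from an assumed equality of canonical periods \cite[\S6.3]{KO}.

Ichino and Prasanna \cite{IP1} constructed the theta lift used here and proved its Rallis inner product formula. They reduced their Conjecture A to the conjecture that this lift is integral and nonzero modulo $p$. Our \S\ref{hodge} is a variant of their construction of Hodge classes \cite{IP2}. We use an ambient group of large rank, which lets us include Hilbert modular varieties. The idea of comparing arithmetic Riemann--Roch formulas in different dimensions by the Jacquet--Langlands correspondence is due to Freixas i Montplet and Sankaran \cite{FS}, who used it to study arithmetic intersection numbers over real quadratic fields.

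\subsection{Organization}
In \S\ref{periods} we treat congruence ideals, define the periods, and reduce Theorem \ref{main} to three statements. These are proved in \S\ref{hodge}, \S\ref{theta} and \S\ref{RR}. The application is in \S\ref{appl}.

\section{Congruence ideals and quadratic periods}\label{periods}
\subsection{Quaternionic Shimura varieties}\label{shimura}
Throughout, $p$ and all weights under consideration satisfy (1), unless we say otherwise. Let $B$ be a quaternion algebra over $F$ split above $p$. Write $\Sigma=\Sigma(B)$ for its set of split real places and $S=S(B)$ for its set of ramified finite places. Put $G_B=\mathrm{Res}_{F/\Q}(B^\times/F^\times)$ and
\[
X_K(\C)=G_B(\Q)\backslash(\C-\R)^\Sigma\times G_B(\mathbb A_f)/K,
\]
with $K$ hyperspecial at $p$. If $K$ is not neat, we pass to a neat normal subgroup of index prime to $p$ and take invariants.

The adjoint representation of $G_B$ over $\tF$ is a sum of three-dimensional orthogonal representations $A_v$, $v\in I$. Let $V_{k_v}\subset\Sym^{k_v/2-1}A_v$ be the harmonic part, of dimension $k_v-1$, and put $V_k=\bigotimes V_{k_v}$. A maximal order gives a lattice in $V_k$ which is self-dual at $p$, and so a local system $\mathbb V_k$ of $\cO$-modules.

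Suppose $\Sigma\neq\emptyset$. Then $X_K$ has a smooth canonical model $\cX_K$ over $\cO_{\tF}\otimes\Z_{(p)}$ \cite{Kis}, which is projective if $B$ is a division algebra. It carries canonical filtered bundles $\cA_v$ and $\cV_{k_v}$ attached to $A_v$ and $V_{k_v}$ \cite{Lov1}. For $v\in\Sigma$ put $\cL_v=\mathrm{Fil}^1\cA_v$. The Kodaira--Spencer map identifies $\Omega^1$ with $\bigoplus_{v\in\Sigma}\cL_v$. Forms of weight $k$ are sections of
\[
\cV_k=\bigotimes_{v\in\Sigma}\cL_v^{k_v/2}\otimes\bigotimes_{v\notin\Sigma}\cV_{k_v}.
\]
We define the Petersson product using the Hodge metrics and the measure $\prod_{v\in\Sigma}dx_vdy_v/(4\pi y_v^2)$. For $B=M_2(F)$, the pointwise norm squared of $f$ is $|f|^2\prod(4\pi y_v)^{k_v}$. If $\Sigma=\emptyset$, forms are sections of $\mathbb V_k$ on the finite set $X_K$, whose points are weighted by the inverse orders of their stabilizers.

We take $f_B$ to be an $E$-rational generator of the $f$-eigenspace in the $\cO$-lattice of forms of Eichler level $\n$. Since $E$ is real, $\langle f_B,f_B\rangle$ is well defined up to $\sim$. For $B=M_2(F)$ this agrees with the $q$-expansion normalization, and the Rankin--Selberg formula gives, under (1) and (2),
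\begin{equation}\label{RS}
\langle f,f\rangle\sim\pi^{-2d}L(1,\mathrm{ad}^0f).
\end{equation}
Here $L$ is the finite part of the $L$-function.

\subsection{Cohomology}
We use the following known results. Let $\m$ be the maximal ideal, in the Hecke algebra away from the level, of a newform of any weight satisfying (3).

\begin{thm}\label{known}
\begin{enumerate}
\item[(a)] $H^i(X_K,\mathbb V_k)_\m=0$ for $i\neq|\Sigma|$. The module $H_K=H^{|\Sigma|}(X_K,\mathbb V_k)_\m$ is torsion-free, and the cup product on it is perfect.
\item[(b)] These groups are Fontaine--Laffaille representations at $p$. Let $D^+$ be the exact functor which takes the top step of the Hodge filtration of the Fontaine--Laffaille module, in its component at $\tF\subset E_\lambda$. Then
\[
D^+\bigl(H^{i+|\Sigma|}(X_K,\mathbb V_k)_\m\bigr)=H^i(\cX_{K,\cO},\cV_k)_\m,
\]
and likewise modulo $\lambda$.
\item[(c)] For a newform $f$, the $f$-eigenspace $M_B(f)$ in the cohomology at the level of $f$ has dimension $2^{|\Sigma|}$. Up to semisimplification, its $\lambda$-adic realization is dual to $\bigotimes_{v\in\Sigma}\rho_f^v$.
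\end{enumerate}
\end{thm}
\begin{proof}
For (a) see \cite[\S7.1 and Theorem 7.5.2]{CT}. One passes to $G_B$ and $\mathbb V_k$ by the Hochschild--Serre spectral sequence below the middle degree and by duality above it. Part (b) is Faltings' comparison theorem \cite[Theorem 5.3]{Fal} for the crystals of \cite[\S3]{Lov2}. For $M_2(F)$ one uses a toroidal compactification \cite[\S5]{Dim05}. For (c) see \cite{Nek}.
\end{proof}

For $\Sigma=\emptyset$ we let $D^+$ be the identity. After inverting $p$, the isomorphism in (b) is the de Rham comparison isomorphism of \cite{DLLZ}. Indeed both are induced by the Poincar\'e lemma for period sheaves; see \cite{TT}.

Condition (4) gives the following consequence, which we use repeatedly:
\begin{equation}\label{JH}
\begin{gathered}
\text{every constituent of $H_K/\lambda$ is the same module $\overline M$,}\\
\dim\overline M=2^{|\Sigma|},\qquad \dim D^+(\overline M)=1 .
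\end{gathered}
\end{equation}

The next lemma is proved by the method of Diamond--Taylor \cite{DT}; compare \cite{Dim09,Zho}.

\begin{lem}[Ihara's lemma]\label{ihara}
Let $\m$ come from an admissible form, and let $K$ be hyperspecial at $q\nmid p$. Then the degeneracy map $(H_K/\lambda)^2\to H_{K_0(q)}/\lambda$ is injective.
\end{lem}
\begin{proof}
Suppose not. By \eqref{JH}, $D^+$ of the kernel is nonzero. This gives a nonzero form modulo $\lambda$, killed by $\m$, which is fixed by two adjacent maximal compact subgroups at $q$. It is therefore fixed by $\SL_2(F_q)$.

Let $Z$ be the zero-dimensional Goren--Oort stratum of the special fibre; if $\Sigma=\emptyset$, let $Z=X_K$. It is, Hecke-equivariantly, a Shimura set of a totally definite quaternion algebra \cite{TX}. It meets every connected component, since the components are permuted transitively by prime-to-$p$ Hecke translation. The leading term of our form along $Z$ is thus a nonzero algebraic modular form on that definite algebra, fixed by $\SL_2(F_q)$. By strong approximation it is fixed by $\SL_2(F_\ell)$ for almost all $\ell$. So $\m$ is Eisenstein, a contradiction.
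\end{proof}

\subsection{Congruence ideals and Tamagawa exponents}
Let $f$ satisfy (1)--(3). Call a prime $q\nmid p$ \emph{special} if $\N q\not\equiv\pm1\pmod p$ and the semisimplification of $\rb_f|_{G_{F_q}}$ is unramified with Frobenius eigenvalues $\epsilon_q$ and $\epsilon_q\N q$, where $\epsilon_q=\pm1$. Every $q\mid\n$ is special. In that case $\epsilon_q=\epsilon_q(f)$ is the eigenvalue of $U_q$ on $f$, and of a uniformizer of $B_q$ on $f_B$ if $q\in S$.

In any deformation at a special prime we can diagonalize a Frobenius lift. Let $u$ be its eigenvalue lifting $\epsilon_q$, and put $x_q=u^2-1$. Since $\N q^2\not\equiv1$, the tame relation forces a generator of tame inertia to act by $\left(\begin{smallmatrix}1&y_q\\0&1\end{smallmatrix}\right)$, and it becomes $x_qy_q=0$. We call $x_q=0$ the \emph{Steinberg condition}. It is formally smooth. It is automatic when $\rb_f$ is ramified at $q$.

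\begin{thm}\label{lift}
Let $\n'$ be a product of distinct special primes, divisible by all primes away from $p$ at which $\rb_f$ ramifies. Then $f$ is congruent to a newform of weight $k$ and level exactly $\n'$.
\end{thm}
\begin{proof}
This is the standard lifting theorem. Impose the Fontaine--Laffaille condition of weight $k$ above $p$, the Steinberg condition at $\n'$, and no ramification elsewhere. The deformation ring has dimension at least one \cite{Boc}. It is finite over $\cO$, and its points in characteristic zero are modular \cite[\S4]{BLGGT}. By genericity of local components, such a point is ramified at every $q\mid\n'$.
\end{proof}

Now let $f$ be admissible. Let $R_S$ classify deformations of $\rb_f$ with cyclotomic determinant which are Fontaine--Laffaille of weight $k$, unramified outside $\n p$, and Steinberg at $S$. Let $\eta_S(f)$ be a positive element of $E$ generating the congruence ideal of $R_S$ at $f$. Let $H$ be the localization of $H_K$, at level $\n$, at the operators $U_q-\epsilon_q$ for $q\mid\n$, $q\notin S$.

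\begin{prop}\label{free}
\begin{enumerate}
\item[(a)] $R_S$ is a reduced finite flat complete intersection. The modules $H$ and $D^+(H)$ are free over it, of ranks $2^{|\Sigma|}$ and $1$.
\item[(b)] $\ord_\lambda\eta_\emptyset(f)=\ord_\lambda\eta_S(f)+\sum_{q\in S}t_f(q)$.
\item[(c)] On $\Lambda_B(f)=H\cap M_B(f)$ the cup product is $\eta_S(f)$ times a perfect pairing, and $D^+(\Lambda_B(f))=\cO f_B$.
\item[(d)] The functional $\ell_f(h)=\eta_S(f)\langle h,f_B\rangle/\langle f_B,f_B\rangle$ maps the integral forms of level $\n$ onto $\cO$.
\end{enumerate}
\end{prop}
\begin{proof}
(a) Let $\n_0$ be the product of the primes of $\n$ which lie in $S$ or at which $\rb_f$ ramifies. Theorem \ref{lift} gives a congruent newform $f_0$ of level $\n_0$. At this level all local conditions are formally smooth. By Theorem \ref{known}(a), the cohomology at Taylor--Wiles levels is free over the rings of diamond operators. So \cite[Theorem 2.1]{Dia} gives the freeness of the cohomology and the complete intersection property at level $\n_0$.

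Add the other primes $q\mid\n$ one at a time. Because $x_qy_q=0$, the length of the cotangent space at $f_0$ grows by at most $\ord_\lambda x_q(f_0)$. The $U_q$-stabilization map is injective modulo $\lambda$ by Lemma \ref{ihara}, and its composite with its adjoint is a unit times $x_q$. So the length of the congruence module grows by exactly $2^{|\Sigma|}\ord_\lambda x_q(f_0)$. The numerical criterion \cite[Theorem 2.4]{Dia} now shows that $H$ is free and that $R_S$ is a complete intersection. It is reduced because it is generated by Hecke operators away from the level. Finally $H/\m H=\overline M$, so $D^+(H)$ is cyclic by \eqref{JH}. It is faithful, hence free.

(b) Every subset of the primes of $\n$ is $S(B)$ for some $B$. Let $q\mid\n$, $q\notin S$. Then $R_{S\cup\{q\}}=R_S/(x_q)$. The ring $R_S/(y_q)$ is zero or is the ring of level $\n/q$. So it is reduced and flat, and its points are those with $x_q\neq0$. Hence the annihilator of $x_q$ is $(y_q)$. Congruence ideals are multiplicative along surjections of Gorenstein rings, so $\eta_S(f)$ and $y_q(f)\eta_{S\cup\{q\}}(f)$ generate the same ideal. By definition $\ord_\lambda y_q(f)=t_f(q)$.

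Parts (c) and (d) follow from freeness over a Gorenstein ring \cite[Lemma 4.17]{DDT} and the exactness of $D^+$. Under an isomorphism $D^+(H)\simeq R_S$, the functional $\ell_f$ is a unit times the Hecke character of $f$.
\end{proof}

\subsection{Quadratic periods}
\begin{defn}
For admissible $f$, put $Q_B(f)=\langle f_B,f_B\rangle/\eta_{S(B)}(f)$.
\end{defn}
If $\Sigma(B)=\emptyset$, then $Q_B(f)\sim1$ by Proposition \ref{free}(c).

\begin{lem}\label{gram}
Let $K$ be of square-free Eichler level, and suppose that all newforms occurring in $H_K$ are admissible. Let $H^-$ be an eigenspace of an Atkin--Lehner involution on $H_K$. Let $m(g)$ be the multiplicity of the newform $g$ in $D^+(H^-)$. Then the Gram determinant of the Petersson product, on an $E$-rational basis of $D^+(H^-)$, is $\sim\prod_gQ_B(g)^{m(g)}$.
\end{lem}
\begin{proof}
Using $E$-linear combinations of degeneracy maps, write $H^-[1/p]$ as an orthogonal sum of copies of spaces $M_B(g_j)$. The $j$-th embedding multiplies the cup product and the Petersson product by the same $a_j\in E^\times$. Let $H'$ be the sum of the images of the $\Lambda_B(g_j)$, and put $b=\prod_ja_j\eta_S(g_j)$.

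The lattice $H^-$ is self-dual, while $H'$ has discriminant $b^{2^{|\Sigma|}}$. So the virtual index of $H'$ in $H^-$ has length $2^{|\Sigma|-1}\ord_\lambda b$. By \eqref{JH}, the virtual index of $D^+(H')$ in $D^+(H^-)$ has length $\frac12\ord_\lambda b$. The Gram determinant of $D^+(H')$ is $\prod_ja_j\langle g_{j,B},g_{j,B}\rangle$. Dividing by $b$ gives the result.
\end{proof}

\subsection{The idea of proof}
The main theorem rests on three computations. Let $f$ be admissible of level $\n\neq(1)$.

\begin{thm}[Hodge computation]\label{A}
If $\Sigma(B)=\Sigma(B')$, then $Q_B(f)\sim Q_{B'}(f)$.
\end{thm}

Since $\n\neq(1)$, this defines $Q_\Sigma(f)$ for every $\Sigma\subset I$. For a partition $\mathcal P$ of $I$ into three possibly empty parts $\Sigma_1,\Sigma_2,\Sigma_3$, put
\[
\Delta_{\mathcal P}(f)=\frac{Q_I(f)}{Q_{\Sigma_1}(f)\,Q_{\Sigma_2}(f)\,Q_{\Sigma_3}(f)} .
\]

\begin{thm}[Theta computation]\label{B}
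\begin{enumerate}
\item[(a)] $\Delta_{\mathcal P}(f)$ is algebraic, and $\ord\Delta_{\mathcal P}(f)\geq0$.
\item[(b)] Let $g$ be an admissible newform of weight $k$ and level divisible by $\n$, congruent to $f$. If $\ord\Delta_{\mathcal P}(g)=0$, then $\ord\Delta_{\mathcal P}(f)=0$.
\end{enumerate}
\end{thm}

\begin{thm}[Riemann--Roch computation]\label{C}
If $p>C(d)$, there is a form $g$ as in Theorem \ref{B}(b) with $\ord\Delta_{\mathcal P}(g)=0$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
These results give $\Delta_{\mathcal P}(f)\sim1$ for every $\mathcal P$. For $v\in\Sigma$, compare the partitions $(\Sigma,\emptyset,I-\Sigma)$ and $(\Sigma-\{v\},\{v\},I-\Sigma)$. We get $Q_\Sigma\sim Q_{\Sigma-\{v\}}Q_{\{v\}}$. Put $c_v=Q_{\{v\}}(f)$ for $v\in I$. Then
\begin{equation}\label{factor}
\langle f_B,f_B\rangle\sim\eta_{S(B)}(f)\prod_{v\in\Sigma(B)}c_v .
\end{equation}
Compare this with the case $B=M_2(F)$ and use Proposition \ref{free}(b).
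\end{proof}

\section{Hodge classes and the change of finite ramification}\label{hodge}
We prove Theorem \ref{A}. We may assume that $B\neq B'$ and $\Sigma\neq\emptyset$. Put $M=M_B(f)$ and $M'=M_{B'}(f)$. These have Betti, de Rham and $\lambda$-adic realizations with coefficients in $E$. The complex and $p$-adic comparison isomorphisms for automorphic local systems are compatible with morphisms of Shimura varieties, Hecke operators and Poincar\'e duality. This includes the noncompact case \cite{DLLZ,LLZ}.

\subsection{An ambient Shimura variety}
Let $B''=BB'$ in the Brauer group. It is a totally indefinite division algebra. There is a skew-hermitian $B''$-space $V$ of rank two with $\mathrm{GU}(V)^0=(B^\times\times B'^\times)/F^\times$ \cite{IP1}. At a real place it corresponds to a four-dimensional quadratic space, which has signature $(2,2)$ for $v\in\Sigma$ and is definite otherwise.

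Fix $m>2d$. Choose a totally definite skew-hermitian space $V_0$ such that $V'=V\oplus V_0$ has signature $(2m,2)$ for $v\in\Sigma$ and is definite otherwise. Let $Y$ be a Shimura variety over $\tF$ for the connected isometry group of $V'$. Let $\mathbb U$ be the local system attached to $\bigotimes_v\Sym^{k_v-2}V'_v$; we enlarge $E$ so that it is defined over $E$.

Restrict a class to the Shimura variety of $V$, and project the coefficients to the harmonic tensors on $V$, which form $V_k\otimes V_k$. Then push forward along the finite \'etale map to the product of the varieties of $B$ and $B'$, and apply a Hecke operator with image in $M\otimes M'$. This gives maps
\[
H^{2|\Sigma|}(Y,\mathbb U)\longrightarrow M\otimes M'=\mathrm{Hom}(M,M')(-|\Sigma|).
\]
Let $\Xi\subset\mathrm{Hom}(M,M')$ be the sum of their images, over all levels and Hecke operators. Its three realizations correspond under the comparison isomorphisms.

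\begin{lem}\label{pure}
$\Xi$ is of Hodge type $(0,0)$.
\end{lem}
\begin{proof}
The boundary of the minimal compactification of $Y$ has codimension at least $(2m-1)|\Sigma|>2|\Sigma|$. So in degree $2|\Sigma|$ the cohomology equals intersection cohomology. By Zucker's conjecture \cite{Loo}, every class is represented by a square-integrable harmonic automorphic form.

At $v\in\Sigma$ the representations which contribute are modules $A_{\mathfrak q}(\mu)$ of $\mathfrak{so}(2m,2)$ with $\dim(\mathfrak u\cap\mathfrak p)\leq2d<m$. Harmonic forms factor through the lowest $K$-type, which has highest weight $\mu+2\rho(\mathfrak u\cap\mathfrak p)$ \cite{VZ}. The noncompact roots are $\pm e_0\pm e_i$ for $1\leq i\leq m$, where $e_0$ belongs to $\mathrm{SO}(2)$. Let $\mathfrak q$ be defined by $(\xi_0;\xi_1,\dots,\xi_m)$.

If $\xi_0\neq0$, then $\dim(\mathfrak u\cap\mathfrak p)\geq m$. So $\xi_0=0$, and then some $\xi_i$ with $i\geq1$ also vanishes. The first fact shows that $\rho(\mathfrak u\cap\mathfrak p)$ has no $e_0$-component. The second shows that $e_0\pm e_i$ are roots of the Levi subalgebra, so $\mu$ has no $e_0$-component either. Thus $\mathrm{SO}(2)$ acts trivially on the lowest $K$-type. This means that the harmonic form has total Hodge type $(|\Sigma|,|\Sigma|)$ at every point.

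Its restriction has the same type and has moderate growth. The component in $M\otimes M'$ is determined by integration against cuspidal harmonic forms \cite{Bor}. Against a form of any other type the integrand vanishes.
\end{proof}

\begin{lem}\label{nonzero}
$\Xi\neq0$.
\end{lem}
\begin{proof}
We use the Weil representation of $B''^1\times\mathrm U(V')$. At $v\in\Sigma$ take the closed Schwartz $2$-form $\varphi_{2,k_v-2}$ of Funke--Millson \cite{FM}, with values in $\Sym^{k_v-2}V'_v$. In the Fock model it is a nonzero multiple of
\[
\Bigl(\sum_az_a\,\omega_{a,1}\Bigr)\wedge\Bigl(\sum_az_a\,\omega_{a,2}\Bigr)\otimes\Bigl(\sum_az_a\,\mathbf e_a\Bigr)^{k_v-2}.
\]
Here $\mathbf e_a$ runs over an orthonormal basis of the positive part, and the $\omega_{a,j}$ are the standard basis of $\mathfrak p^*$. At $v\notin\Sigma$ take the last factor alone. For any finite Schwartz function and any fixed $b\in B''^1(\mathbb A_F)$, the theta series is a closed form on $Y$.

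The displayed formula shows that its restriction and projection is the corresponding theta form for $V$, multiplied by the value at $b$ of a theta series of $V_0$. This value can be made nonzero by the choice of the finite Schwartz function.

Pair the theta form for $V$ with a Hecke translate of $f_B\otimes\overline{f_{B'}}$. The result is the value at $b$ of a theta lift to $B''$. The theta lift of the representation generated by $f_B\otimes f_{B'}$ is nonzero, by \cite[Theorem 1]{IP1} and adjointness. By Howe duality it is the tensor product of the local theta maps. At $v\in\Sigma$ the relevant component of our Schwartz form is $(z_1\pm iz_2)^{k_v}$. At $v\notin\Sigma$ the components are the harmonic polynomials of degree $k_v-2$. These are the joint harmonics of the $K$-types of minimal degree, so the local maps are nonzero on them \cite{How}. Hence the pairing is nonzero for a suitable $b$ and suitable finite data.
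\end{proof}

\subsection{Comparison of the periods}
\begin{proof}[Proof of Theorem \ref{A}]
Each $\rho_f^v$ has Zariski dense projective image. By (4), no two of them are twists of each other. By Goursat's lemma, the image of $G_{\tF}$ is Zariski dense in $\mathrm{PGL}_2^\Sigma$. So the $\lambda$-adic realization of $\mathrm{Hom}(M,M')$ is the sum of the distinct irreducible representations $\bigotimes_{v\in T}\mathrm{ad}^0\rho_f^v$, for $T\subset\Sigma$. Those with $T\neq\emptyset$ have a nonzero Hodge--Tate weight at $\tF\subset E_\lambda$. By Lemmas \ref{pure} and \ref{nonzero}, $\Xi$ is therefore the line of Galois-equivariant maps.

Let $u$ and $u'$ be $E$-rational generators of its Betti and de Rham realizations. They multiply the cup products by constants $a,b\in E^\times$. Write $u'=\gamma_\infty u$ under the complex comparison and $u'=\gamma_pu$ under the $p$-adic one. Both comparisons respect cup products, so
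\[
\gamma_\infty^2=b/a=\gamma_p^2 .
\]
Write $u'(f_B)=ef_{B'}$ with $e\in E$, and put $\eta=\eta_{S(B)}(f)$ and $\eta'=\eta_{S(B')}(f)$.

Since $\overline M$ is irreducible, $u(\Lambda_B(f))=c\Lambda_{B'}(f)$ for some $c\in E$. Proposition \ref{free}(c) gives $c^2\eta'\sim a\eta$. Applying $D^+$, we get $e^2\sim c^2\gamma_p^2\sim b\eta/\eta'$.

The Petersson norm is the absolute value of the cup product of a class with its conjugate, times a constant depending only on $\Sigma$ and $k$. Since $u$ is real,
\[
e^2\langle f_{B'},f_{B'}\rangle=|\gamma_\infty|^2|a|\,\langle f_B,f_B\rangle=|b|\,\langle f_B,f_B\rangle .
\]
The two relations give $Q_B(f)\sim Q_{B'}(f)$.
\end{proof}

\section{Integrality of the theta kernel}\label{theta}
We prove Theorem \ref{B}.

\subsection{An abelian scheme}\label{abelian}
Let $B_1,B_2,B_3$ be quaternion algebras split above $p$, with trivial product in the Brauer group, such that the sets $\Sigma_i=\Sigma(B_i)$ partition $I$. Then $B_1\otimes B_2\otimes B_3=\mathrm{End}_F(W)$ with $\dim_FW=8$. The product of the canonical involutions is the adjoint involution of a symplectic form on $W$. Writing $\nu$ for the reduced norm, we obtain a homomorphism
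\[
J=\{(b_1,b_2,b_3):\nu(b_1)\nu(b_2)\nu(b_3)=1\}\longrightarrow\mathrm{Sp}(W).
\]
At each real place exactly one factor is split, and it supplies a complex structure on $W_v$. We scale the symplectic form so that it is a polarization at every real place.

The scalars and the groups $\mathrm{Res}_{F/\Q}B_i^1$ with $\Sigma_i\neq\emptyset$ then generate a Shimura datum of Hodge type. Its components and their Hecke translates are finite \'etale covers of the components of $\cX_1\times\cX_2\times\cX_3$, compatibly with the canonical bundles \cite{Kis,Lov1}. They carry a principally polarized abelian scheme of dimension $4d$, with Hodge bundle $\cE=\bigoplus_v\cE_v$.

Let $v\in\Sigma_i$ and $\{i,j,l\}=\{1,2,3\}$. The fibre of $\cE_v$ is the tensor product of a line, coming from $B_i$, with two planes, coming from $B_j$ and $B_l$. In particular $\Sym^2\cE_v$ contains a distinguished line $\det_v$. We have
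\begin{gather}
\cE_v^{\otimes2}\simeq\cL_v\otimes(\mathbf 1\oplus\cA_{j,v})\otimes(\mathbf 1\oplus\cA_{l,v}),\label{Ev}\\
\det\cE_v\simeq\cL_v^2,\qquad
\Sym^{k_v-2}\cE_v/({\det}_v)\simeq\cL_v^{k_v/2-1}\otimes\cV_{j,k_v}\otimes\cV_{l,k_v}.\label{Sym}
\end{gather}
These come from isomorphisms of representations of the Hodge parabolic, the similitude character being trivialized by the polarization. They are integral isomorphisms at $p$. They are isometries up to algebraic factors which are units at all primes above $p$.

\subsection{The kernel}
We may assume that no part of $\mathcal P$ equals $I$. Fix a prime $q_0\mid\n$. The three numbers $d-|\Sigma_i|$ have even sum. After renumbering, we can therefore choose the $B_i$ with
\[
S(B_2)=\emptyset,\qquad S(B_1)=S(B_3)=:S\subset\{q_0\}.
\]
They are division algebras. Put $f_i=f_{B_i}$.

Let $\omega$ be the Weil representation of $J(\mathbb A_F)$ constructed in \cite{IP1}. At a finite place $q$, the algebra $B_2$ splits, and $\omega$ is Shimizu's representation on $\mathcal S(B_{3,q})$. We choose the splitting of $B_{2,q}$ so that the additive character in this model is unramified. Let $\varphi_q$ be the characteristic function of an Eichler order of level $\n$, which is maximal if $q\in S$. It is fixed by the level subgroups.

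\begin{prop}\label{integral}
There is a vector-valued Schwartz function $\varphi_\infty$ with the following properties.
\begin{enumerate}
\item[(a)] Its components in an orthonormal basis are joint harmonics of degree $k_v-2$ at each $v$. Their squared norms are $\sim\pi^{2d}$.
\item[(b)] The theta function of $\varphi_\infty\otimes\bigotimes\varphi_q$ is a section of $\cV_k\boxtimes\cV_k\boxtimes\cV_k$ which is defined over $\overline\Q$ and integral at all primes above $p$.
\end{enumerate}
\end{prop}
\begin{proof}
By weak approximation, every component is reached by a translate prime to $p$. The corresponding finite Schwartz function $\phi$, on a Lagrangian $\Q^{4d}$, is standard at $p$ and has $p$-integral algebraic values. Indeed the Weil operators away from $p$ involve only roots of unity and square roots of other primes. On the Siegel upper half space consider
\[
\vartheta(\tau,u)=\sum_{x\in\Q^{4d}}\phi(x)\exp\bigl({}^tx\,u-\tfrac12\,{}^tu\,R\,u\bigr)\,e^{\pi i\,{}^tx\tau x},\qquad R=(4\pi\,\mathrm{Im}\,\tau)^{-1}.
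\]
Here $u=2\pi iz$ is the coordinate on the Lie algebra of the abelian variety. The Taylor coefficient of degree $r$ is a nearly holomorphic Siegel form of level prime to $p$, with values in $\Sym^r\cE\otimes(\det\cE)^{1/2}$. We take tensor squares to avoid the square root. This does not affect integrality.

A nearly holomorphic form is an algebraic rule on abelian varieties with a Lagrangian splitting of the Hodge filtration, and $R$ is the coordinate of the splitting at the cusp \cite[\S2]{Liu}. For $r<p$, the coefficients of the expansion above are polynomials in $R$ with $p$-integral coefficients. By the $q$-expansion principle the rule is $p$-integral. The expansion also shows that a change of splitting by a quadratic form $R'$ multiplies $\vartheta$ by $\exp(-\frac12\,{}^tuR'u)$.

Pull back to the varieties of \S\ref{abelian}. Splittings compatible with the Hodge tensors exist locally on the integral model. Two of them differ by a combination of the $\det_v$. Hence the coefficient of multidegree $(k_v-2)_v$, taken modulo the $\det_v$, does not depend on the splitting. By \eqref{Sym} it is an integral section of $\cV_k\boxtimes\cV_k\boxtimes\cV_k$. The Hodge decomposition is such a splitting, so this section is the theta function of a Schwartz function $\varphi_\infty$. This proves (b).

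The Hodge norm of $(du_1\wedge\dots\wedge du_{4d})^{1/2}$ is $\det(R)^{-1/4}$. The function $\det(R)^{-1/4}e^{\pi i\,{}^tx\tau x}$ has squared $L^2$-norm $(2\pi)^{2d}$. In orthonormal coordinates the remaining exponential is the generating function of the Hermite polynomials. Its coefficient of multi-index $r$ contributes a factor $1/r!$ to the squared norm. Reduction modulo the $\det_v$ is the projection to joint harmonics. Since all degrees are less than $p$, this proves (a).
\end{proof}

The adelic quotient of $J$ modulo its centre covers a union of components of $X_1\times X_2\times X_3$, with degree a power of $2$. Let $\Theta$ be the trace of our section, extended by zero to the other components. By \cite[Theorem 1]{IP1} and the uniqueness of new vectors,
\begin{equation}\label{alpha}
(1\otimes1\otimes\ell_f)(\Theta)=\alpha(f)\,f_1\otimes f_2
\end{equation}
for an algebraic number $\alpha(f)$. By Propositions \ref{integral} and \ref{free}(d), it is integral at every prime above $\lambda$. Since $E$ is real, the same holds for $\overline{\alpha(f)}$.

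\subsection{The inner product formula}
Theorem \ref{B}(a) follows from the next statement, which is the form of \cite[Theorem 2]{IP1} suited to our Schwartz function.

\begin{prop}\label{rallis}
$|\alpha(f)|^2\sim\Delta_{\mathcal P}(f)$.
\end{prop}
\begin{proof}
Let $T$ be the set of places dividing $\n\infty$. With Tamagawa measures, and up to a power of $2$, the Rallis inner product formula \cite[Chapter 4]{IP1} reads
\[
\langle\theta_\varphi(h),\theta_\varphi(h)\rangle=\frac{L^T(1,\mathrm{ad}^0f)}{\zeta_F^T(2)^2}\int_{B_3^1(F_T)}\langle\omega(b)\varphi,\varphi\rangle\langle bh,h\rangle\,db .
\]
Here $h$ lies in the representation generated by $f_3$, and the data are unramified outside $T$. By (2), the Euler factors at $q\mid\n$ are units.

On each of $G_{B_1},G_{B_2},G_{B_3}$ and $B_3^1$, the measure of \S\ref{shimura} is $\sim z$ times the Tamagawa measure, where $z=\pi^{-2d}\zeta_F(2)$. Changing to these measures multiplies the left side by $z^4$ and the integral by $z^2$. So the factor in front of the integral becomes $\pi^{-4d}L(1,\mathrm{ad}^0f)$.

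We compute the local integrals, divided by the squared norms of the two vectors. For $q\in S$, the compact group $B_{3,q}^1$ fixes both vectors, and we get $1$. For $q\mid\n$ with $q\notin S$, an Iwahori double coset of length $l$ has volume $\N q^{\,l}$. On it the coefficient of $\varphi_q$ is $\N q^{-l}$, and the Steinberg coefficient is $(-\N q)^{-l}$. We get
\[
1+2\sum_{l\geq1}(-\N q)^{-l}=\frac{\N q-1}{\N q+1}\sim1 .
\]
At a real place, a joint harmonic is isotypic under $B^1_{3,v}$ for the square-integrable representation of weight $k_v$. Schur orthogonality gives the inverse of its formal degree, which is $k_v-1$ up to a power of $2$. Summing over components introduces only further powers of $k_v-1$.

The finite Schwartz functions have unit norm up to $\sim$. By Proposition \ref{integral}(a) and \eqref{RS},
\[
\langle\theta(f_3),\theta(f_3)\rangle\sim\langle f,f\rangle\langle f_3,f_3\rangle .
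\]
By \eqref{alpha}, $\theta(f_3)$ is $\alpha(f)Q_{B_3}(f)\,f_1\otimes f_2$ up to a power of $2$. Therefore
\[
|\alpha(f)|^2\,Q_{\Sigma_3}^2\cdot\eta_SQ_{\Sigma_1}\cdot\eta_\emptyset Q_{\Sigma_2}\sim\eta_\emptyset Q_I\cdot\eta_SQ_{\Sigma_3},
\]
and the congruence numbers cancel.
\end{proof}

\subsection{Congruences}
\begin{proof}[Proof of Theorem \ref{B}(b)]
Let $g$ have level $\n\mathfrak r$, and let $\Theta'$ be the kernel of that level for the same $B_i$. By Proposition \ref{rallis} and integrality, $\ord\alpha(g)=0$.

Localize the forms of level $\n\mathfrak r$ on $B_3$ at the maximal ideal of $g$, including the operators $U_q$. The adjoint of the stabilization map sends this module onto the localized module of level $\n$, by Lemma \ref{ihara} and the exactness of $D^+$. Compose it with $\ell_f$ and call the result $\ell'$. Both $\ell'$ and $\ell_g$ are surjective Hecke eigenfunctionals on a module which is free of rank one over a local Hecke algebra. So they are proportional modulo $\lambda$, and
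\begin{equation}\label{nonvan}
(1\otimes1\otimes\ell')(\Theta')\not\equiv0
\end{equation}
modulo the maximal ideal of $\overline{\Z}_p$.

The functional $\ell'$ is obtained from $\ell_f$ by replacing $f_3$, in the numerator, with an integral combination of its translates at primes $q\mid\mathfrak r$. At such a prime let $\Pi$ be the local component of $f$, with spherical vector $h_0$. Use the Kirillov model in the second factor. The local theta map is unique up to a scalar, and it is given by \cite[II.2]{Wal}
\[
t(\varphi,h)(a)=|a|\int_{\det b=a}\varphi(b)\,\Pi(b)h\,db .
\]
It sends the spherical data to $h_0\otimes W_0$, where $W_0$ is the spherical Kirillov function with $W_0(1)=1$. So this normalization corresponds to the global constant $\alpha(f)$.

Let $\varphi$ be the characteristic function of the Eichler order. Let $h$ be an Iwahori-fixed integral combination of translates of $h_0$. Then $t(\varphi,h)=h'\otimes W_0+h''\otimes W_1$, where $W_1(a)=W_0(a/\varpi_q)$. Evaluating at $a=1$ and $a=\varpi_q$ shows that $h'$ and $h''$ are integral combinations of translates of $h_0$. Here we use that Iwahori subgroups have unit volume.

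So the left side of \eqref{nonvan} is $\alpha(f)$ times an integral form, and $\ord\alpha(f)=0$. The same argument, with $\iota$ composed with complex conjugation, gives $\ord\overline{\alpha(f)}=0$.
\end{proof}

\section{Averages of periods and arithmetic Riemann--Roch}\label{RR}
We prove Theorem \ref{C}.

\subsection{The constant $C(d)$}
For $t>0$ and a real polynomial $P$ of degree at most $d+1$ in $n=(n_v)_{v\in I}$, put
\[
\mathcal I_t(P)=t^d\int_{\R_{>0}^I}P(n)\,e^{-t\sum n_v}\,dn .
\]
\begin{lem}\label{quadrature}
There are a rational $t>0$ and a finite set $\mathcal N$ of $d$-tuples of positive odd integers, depending only on $d$, such that $\mathcal I_t$ lies in the interior of the convex cone spanned by the evaluations at the points of $\mathcal N$.
\end{lem}
\begin{proof}
The functional $\mathcal I_1$ is strictly positive on every nonzero polynomial which is nonnegative on the orthant. By convex duality it lies in the interior of the cone spanned by all evaluations at points of $\R_{>0}^I$. It then lies in the interior of the cone spanned by finitely many of them. This persists when the points move slightly. For small rational $t$ we may move them to points $tn$ with all $n_v$ odd. Now rescale the variables.
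\end{proof}

Put $C(d)=1+\max_{n\in\mathcal N}\sum_v(n_v+1)$, and assume $p>C(d)$. Write $k^0$ for the weight of $f$. Let $\mathcal K$ consist of the $\mathrm{Gal}(\tF/\Q)$-conjugates of $k^0$ and of the weights $n+1$, $n\in\mathcal N$. All of them satisfy (1).

\subsection{The auxiliary level}
We need a level at which every Hecke eigensystem is admissible. Fix $q_0\mid\n$. Given three more primes, put $\mathfrak N=\n q_+q_-q_1$. Let $\mathcal F(k)$ be the set of newforms $g$ of weight $k$ and level $\mathfrak N$ with
\begin{equation}\label{sign}
\epsilon_{q_+}(g)\,\epsilon_{q_-}(g)=-1 .
\end{equation}
For $\emptyset\neq\Sigma\subset I$, let $B_\Sigma$ be ramified at $I-\Sigma$, at the primes of $\mathfrak N/q_0$, and at $q_0$ if parity requires it. Let $w$ be the product of the Atkin--Lehner involutions at $q_+$ and $q_-$.

\begin{lem}\label{aux}
One can choose special primes $q_+,q_-,q_1$ for $f$ with the following properties.
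\begin{enumerate}
\item[(a)] $f$ is congruent to a member of $\mathcal F(k^0)$.
\item[(b)] A newform $g$ of level $\mathfrak N$ or $\mathfrak N/q_0$ and of any even weight which satisfies \eqref{sign} also satisfies (3). It is admissible if its weight lies in $\mathcal K$.
\item[(c)] For $K$ of level $\mathfrak N$ or $\mathfrak N/q_0$ in $G_{B_\Sigma}$, the arithmetic groups attached to $K\langle w\rangle$ are torsion-free. Moreover $w=1$ on the one-dimensional automorphic representations of level $K$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\mathfrak X_0$ be the set of representations $G_F\to\mathrm{GL}_2(\overline\F_p)$ which are unramified outside $p$ and have image of order prime to $p$. Each becomes abelian over an extension of degree at most $60$. So $\mathfrak X_0$ is finite, by Hermite's theorem and class field theory. Let $\mathfrak X_1$ be the finite set of residual representations of newforms, of weight in $\mathcal K$ and level dividing $\n$, which satisfy (3) but not (4). Let $L$ be the compositum of $\tF(\zeta_p)$, the narrow Hilbert class field, and the fields cut out by $\mathfrak X_0\cup\mathfrak X_1$.

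By Dickson's theorem, the projective image of $\rb_f$ lies between $\mathrm{PSL}_2(\F)$ and $\mathrm{PGL}_2(\F)$ for a finite field $\F$. We claim that $\rb_f(G_L)\supset\SL_2(\F)$. Since $\SL_2(\F)$ is perfect, taking commutators reduces the claim to each field in the compositum. It is clear for abelian extensions and for those of degree prime to $p$; note that $p>d$. If it failed for the field of some $\rb'\in\mathfrak X_1$, then $\rb'$ and $\rb_f$ would have the same projective kernel. They would then differ by a twist and an automorphism of $\overline\F_p$. This is impossible, because only one of them satisfies (4).

Choose $\gamma\in G_{\tF}$ whose mod $p$ cyclotomic character is $2$. Then $\rb_f(\gamma^2)$ lies in $\mathrm{GL}_2(\F)$ and has determinant $4$. So the coset $\gamma^2G_L$ contains elements with images $\pm\mathrm{diag}(1,4)$. By Chebotarev's theorem, choose primes $q_\pm$ of degree one with these Frobenius elements. They are special, with opposite signs.

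Suppose that $b\in B_\Sigma^\times$ has nontrivial finite order modulo $F^\times$ and lies in a conjugate of $K\langle w\rangle$. Then $F(b)$ is a quadratic extension of $F$ which is either cyclotomic or equal to $F(\sqrt{-\nu(b)})$. In the second case it is unramified outside $2q_+q_-\infty$. There are finitely many such fields. Adjoin them to $L$ and choose $q_1$ in the same way as $q_+$. Its Frobenius is a square, so $q_1$ splits in all these fields. Hence none of them embeds in $B_\Sigma$. Likewise all unramified quadratic characters are trivial at $q_\pm$. This proves (c). We take the three primes to lie over distinct rational primes, prime to $p\N\n$. Theorem \ref{lift} gives (a).

Let $g$ be as in (b). If $\rb_g$ factored through $\mathrm{Gal}(L/F)$, its traces at $q_+$ and $q_-$ would agree. These traces are $5\epsilon_{q_\pm}(g)$, so \eqref{sign} shows that $\rb_g\notin\mathfrak X_0\cup\mathfrak X_1$. Inertia at the primes of $\mathfrak N$ is unipotent, so an image of order prime to $p$ would force $\rb_g\in\mathfrak X_0$. Thus $p$ divides the order of the image of the semisimple representation $\rb_g$, and (3) follows from Dickson's theorem.

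Let the weight of $g$ lie in $\mathcal K$. If $\rb_g$ is unramified at $q_+q_-q_1$, it comes from a level dividing $\n$ by Theorem \ref{lift}. Then (4) holds because $\rb_g\notin\mathfrak X_1$. Otherwise $\rb_g$ is ramified at a prime whose residue characteristic splits completely in $\tF$, and at no other prime of that characteristic. For each $v$, some inertia subgroup of $G_{\tF}$ then acts by a nontrivial unipotent group in $\rb_g^{\,v}$ and trivially in the other conjugates. Its normal closure acts absolutely irreducibly in $\rb_g^{\,v}$ and trivially in the others. This gives (4).
\end{proof}

\begin{lem}\label{torsionfree}
For $k\in\mathcal K$ and $K$ as in Lemma \ref{aux}(c), the complex $R\Gamma(\cX_{K,\cO},\cV_k)^{w=-1}$ is a free module in degree zero. All newforms occurring in it are admissible.
\end{lem}
\begin{proof}
Let $\Omega$ be the canonical bundle, which is ample. We claim that every eigensystem of the Hecke operators and $w$ in the cohomology of $\cV_k/\lambda$ occurs in $H^0(\cX_K,\cV_k\otimes\Omega^b)$ for some large $b$. The argument is that of Goldring--Koskivirta \cite{GK}. The closure of each Ekedahl--Oort stratum carries a Hecke-invariant section $h$ of a positive power of $\Omega$, which vanishes exactly on its boundary \cite{GK,SZ}.

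We prove the claim for all equivariant subquotients $\mathcal G$ of twists of $\cV_k/\lambda$ by powers of $\Omega$. We induct on a closed union of strata containing the support. Filtering by the powers of the ideal of the closure of a maximal stratum, we may assume that $\mathcal G$ is a sheaf on that closure. The kernel and cokernel of multiplication by $h^r$ are supported on the boundary. For large $r$, the target has no higher cohomology, and its sections form a subquotient of some $H^0(\cX_K,\cV_k\otimes\Omega^b)$. The claim follows.

By Lemma \ref{aux}(b), every maximal ideal in the support of our complex therefore satisfies (3). The lemma follows from Theorem \ref{known}(a),(b) and Lemma \ref{aux}(b).
\end{proof}

\subsection{The determinant of cohomology}
Fix $\Sigma\neq\emptyset$ and put $\mathcal Y=\cX_K/w$. It is the quotient of a smooth model of neat level by a group of order prime to $p$. The group acts freely on the generic fibre by Lemma \ref{aux}(c). It also acts freely in characteristic $p$, because its fixed loci are smooth over the base. So $\mathcal Y$ is smooth and projective. We spread it out, with its bundles, over $\cO_{\tF}[1/N_0]$ for some $N_0$ prime to $p$.

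If $B_\Sigma$ is ramified at $q_0$, we use the level $\mathfrak N$. Otherwise every additive quantity below means its value at level $\mathfrak N$ minus twice its value at level $\mathfrak N/q_0$. In both cases each representation of conductor $\mathfrak N$ is counted once, and the old ones cancel.

For $\sigma\in\mathrm{Gal}(\tF/\Q)$, the conjugate of $\mathcal Y$ by $\sigma$ is the variety attached to $\sigma\Sigma$, and $\cA_v$ becomes $\cA_{\sigma v}$ \cite[II.4--5, III.5]{Mil}. The integral models correspond too, since they are canonical. We use the Hodge metrics at every $\sigma$. The Kodaira--Spencer isomorphism then gives a K\"ahler metric, which is a universal multiple of the product of the Poincar\'e metrics.

Define a $\Q$-linear map $\mathsf v:\R\to\Q$ by $\mathsf v(x)=\ord(e^x)$. It kills $\log\ell$ for all primes $\ell\neq p$. So it can be applied to arithmetic degrees over $\cO_{\tF}[1/N_0]$.

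In $\widehat{\mathrm{CH}}^*(\mathcal Y)_\Q$ put $y_v=\frac12\widehat c_1(\cL_v)$ for $v\in\Sigma$. For $v\notin\Sigma$ put $y_v^2=-\frac14\widehat c_2(\cA_v)$; only even powers of these $y_v$ will occur. Define
\begin{equation}\label{P}
P_\Sigma(n)=-2\,\mathsf v\,\widehat{\deg}\Bigl(\prod_{v\in\Sigma}\frac{y_ve^{n_vy_v}}{\sinh y_v}\prod_{v\notin\Sigma}\frac{\sinh n_vy_v}{\sinh y_v}\Bigr).
\end{equation}
The arithmetic degree is taken of the part of degree $|\Sigma|+1$. So $P_\Sigma$ is a rational polynomial of degree at most $d+1$. Put $P_\emptyset=0$.

\begin{prop}\label{average}
There are rational numbers $r_v(k)$, independent of $\Sigma$, such that for all $\Sigma\subset I$ and $k\in\mathcal K$,
\[
\sum_\sigma\ \sum_{g\in\mathcal F(\sigma k)}\ord Q_{\sigma\Sigma}(g)=P_\Sigma(k-1)+\sum_{v\in\Sigma}r_v(k).
\]
\end{prop}
\begin{proof}
Both sides vanish for $\Sigma=\emptyset$. Otherwise let $\cV$ be the twist of $\cV_k$ on $\mathcal Y$ by the line bundle of order two attached to $w$. Its cohomology is the complex of Lemma \ref{torsionfree}. Let $s$ generate its determinant at all primes above $p$. The theorem of Gillet--Soul\'e \cite{GS} states that, modulo logarithms of primes other than $p$,
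\[
-\sum_\sigma\bigl(\log\|s\|_{L^2,\sigma}+T_\sigma\bigr)=\widehat{\deg}\bigl(\ach(\cV)\widehat{\mathrm{Td}}(\mathcal Y)\bigr)-\frac12\sum_\sigma\int\mathrm{ch}(\cV)\,\mathrm{Td}(\mathcal Y)\,\mathrm R(\mathcal Y).
\]
Here $T_\sigma$ is the analytic torsion and $\mathrm R$ is the additive $R$-genus. We apply $-2\mathsf v$ and examine the four terms.

\emph{Characteristic classes.} The tangent bundle is $\bigoplus_{v\in\Sigma}\cL_v^{-1}$, so $\widehat{\mathrm{Td}}=\prod_{v\in\Sigma}y_ve^{-y_v}/\sinh y_v$. For $v\notin\Sigma$, the bundle $\cA_v$ is self-dual of rank three, so $\ach(\cA_v)=1+2\cosh2y_v$. The Clebsch--Gordan decompositions are orthogonal, and they are integral at $p$ in our range. They give $\ach(\cV_{k_v})=\sinh((k_v-1)y_v)/\sinh y_v$. So the arithmetic degree contributes $P_\Sigma(k-1)$.

\emph{The $R$-genus.} As differential forms, $c_1(\cL_v)^2=0$, and the $\cA_v$ with $v\notin\Sigma$ are flat. Put $\delta=\int\prod_{v\in\Sigma}\frac12c_1(\cL_v)$. The Hirzebruch--Riemann--Roch theorem gives
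\begin{equation}\label{delta}
\#\mathcal F(k)=\delta\prod_{v\in I}(k_v-1).
\end{equation}
So $\delta$ is independent of $\Sigma$. The $R$-genus term is a universal constant times $[\tF:\Q]\,\delta\sum_{v\in\Sigma}\prod_{u\neq v}(k_u-1)$. This has the required shape.

\emph{The $L^2$-norm.} By Lemmas \ref{torsionfree} and \ref{gram}, the Gram determinant of the Petersson product at $\sigma$ has valuation $\sum_{g\in\mathcal F(\sigma k)}\ord Q_{\sigma\Sigma}(g)$. The $L^2$-product is $\frac12c^{|\Sigma|}$ times the Petersson product, for a universal constant $c$. So the discrepancy is $|\Sigma|$ times a number independent of $\Sigma$.

\emph{Analytic torsion.} $T_\sigma$ is a fixed multiple of the derivative at $0$ of $\sum_j(-1)^jj\,\zeta_j(s)$, where $\zeta_j$ is the zeta function of the Laplacian on $(0,j)$-forms. Take $\sigma=1$ for notation. The Dolbeault complex is a sum over automorphic representations $\Pi$, which are infinite-dimensional by Lemma \ref{aux}(c). The summand of $\Pi$ is the tensor product, over $v\in\Sigma$, of the lowering operators from weight $k_v$ to weight $k_v-2$ in $\Pi_v$.

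A nonzero factor is either a line in degree zero or an acyclic complex of two lines. The first case occurs exactly when $\Pi_v$ is the discrete series of weight $k_v$. The Laplacian is a scalar on the summand. If there are $r$ acyclic factors, the summand is counted with weight $\sum_j(-1)^jj\binom rj$, which vanishes unless $r=1$.

So the zeta function is a sum over $v\in\Sigma$. By the Jacquet--Langlands correspondence, the term at $v$ runs over the cuspidal representations of $\mathrm{PGL}_2(\mathbb A_F)$ of conductor $\mathfrak N$ which satisfy \eqref{sign}, are acyclic at $v$, and are discrete series of weight $k_u$ at every $u\in I-\{v\}$. The eigenvalue depends only on $\Pi_v$ and $k_v$. This term is therefore independent of $\Sigma$; it is the zeta function for $\Sigma=\{v\}$.
\end{proof}

\subsection{A relation among arithmetic intersection numbers}
We do not compute $P_\Sigma$. One linear functional of it suffices.

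\begin{prop}\label{laplace}
For rational $t>0$ there is a number $c(t)$, independent of $\Sigma$, such that $\mathcal I_t(P_\Sigma)=c(t)\,|\Sigma|$.
\end{prop}
\begin{proof}
We use the following theorem of K\"ohler and Maillot--R\"ossler \cite{Koh,MR}, which rests on the fixed point formula of \cite{Tan}. Let $\cE$ be the Hodge bundle, with its $L^2$-metric, of a principally polarized abelian scheme over an arithmetic variety on which $2$ is invertible. Then for $j\geq1$,
\begin{equation}\label{KMR}
\ach^{[2j]}(\cE)=a\bigl(\kappa_j\,\mathrm{ch}^{[2j-1]}(\cE)\bigr).
\end{equation}
The $\kappa_j$ are universal real constants, and $a$ is the map from forms to arithmetic Chow groups.

Let $\Sigma\neq\emptyset$. Apply \S\ref{abelian} with $B_1=B_\Sigma$, with $\Sigma(B_2)=I-\Sigma$, and with $B_3$ totally definite. Restrict to the fibre over a $p$-integral algebraic point of $\cX_2\times\cX_3$. After extending the ground field and enlarging $N_0$, we get an abelian scheme over a finite cover of each component of $\mathcal Y$. We may compute on these covers. The isomorphism \eqref{Ev} respects the metrics at every complex embedding, because the tensors defining it are absolute Hodge.

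On these covers the bundles belonging to $B_2$ and $B_3$ come from the arithmetic base curve, where classes of degree at least two vanish. Taking square roots in \eqref{Ev}, we find that the even part of $\ach(\cE_v)$ is $4\cosh y_v$ for every $v\in I$. The Chern form $\mathrm{ch}(\cE)$ is $4d+2\sum_{v\in\Sigma}c_1(\cL_v)$. So \eqref{KMR} gives, with a universal constant $\kappa$,
\[
\beta:=\sum_{v\in I}y_v^2=a\Bigl(\kappa\sum_{v\in\Sigma}c_1(\cL_v)\Bigr),\qquad\sum_{v\in I}y_v^{2j}=0\quad(j\geq2).
\]
Also $\beta^2=0$, since the form defining $\beta$ is closed.

Now apply $\mathcal I_t$ to the class in \eqref{P}, one coefficient at a time. We have the formal identities
\[
t\int_0^\infty e^{ny}e^{-tn}dn=\frac{1+y/t}{1-y^2/t^2},\qquad
t\int_0^\infty\sinh(ny)\,e^{-tn}dn=\frac{y/t}{1-y^2/t^2}.
\]
The class becomes
\[
t^{|\Sigma|-d}\prod_{v\in\Sigma}\Bigl(1+\frac{y_v}t\Bigr)\prod_{v\in I}\frac{y_v}{(1-y_v^2/t^2)\sinh y_v}.
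\]
The last product is symmetric in all the $y_v^2$. By the relations above it equals $1+(t^{-2}-\frac16)\beta$. The first product has no term of degree $|\Sigma|+1$. So the part of that degree is
\[
t^{1-d}\bigl(t^{-2}-\tfrac16\bigr)\sum_{v\in\Sigma}\beta\prod_{u\in\Sigma-\{v\}}y_u .
\]
Each of the $|\Sigma|$ summands has arithmetic degree $\kappa\delta[\tF:\Q]$. This is independent of $\Sigma$ by \eqref{delta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Put $D=P_I-P_{\Sigma_1}-P_{\Sigma_2}-P_{\Sigma_3}$. The numbers $r_v(k)$ in Proposition \ref{average} cancel. So for $k\in\mathcal K$,
\[
D(k-1)=\sum_\sigma\ \sum_{g\in\mathcal F(\sigma k)}\ord\Delta_{\sigma\mathcal P}(g).
\]
Every $g$ here is admissible by Lemma \ref{aux}(b). Hence every term is nonnegative by Theorem \ref{B}(a). In particular $D\geq0$ on $\mathcal N$.

Proposition \ref{laplace} gives $\mathcal I_t(D)=0$. By Lemma \ref{quadrature}, for small $\varepsilon>0$ the functional $P\mapsto\mathcal I_t(P)-\varepsilon P(k^0-1)$ is a nonnegative combination of evaluations on $\mathcal N$. Hence $D(k^0-1)\leq0$, and every term of $D(k^0-1)$ is zero. So $\ord\Delta_{\mathcal P}(g)=0$ for all $g\in\mathcal F(k^0)$. One of these forms is congruent to $f$ by Lemma \ref{aux}(a).
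\end{proof}

\section{Arithmetic applications}\label{appl}
Let $A$ be a modular semistable elliptic curve over $F$, with conductor $\n\neq(1)$, minimal discriminant $\mathfrak D$ and newform $f$. Let $\omega_A$ be an invariant differential which generates the N\'eron lattice at all primes above $p$. For $v\in I$ put
\[
\Omega_v(A)=\Bigl|\int_{A_v(\C)}\omega_A\wedge\overline{\omega_A}\Bigr|.
\]
Let $H^1_f(F,\mathrm{ad}^0A[p^\infty])$ be the Bloch--Kato Selmer group of $\mathrm{ad}^0(T_pA)\otimes\Q_p/\Z_p$.

\begin{cor}\label{BK}
Suppose that $f$ and $p$ satisfy the hypotheses of Theorem \ref{main}.
\begin{enumerate}
\item[(a)] $c_v\sim\Omega_v(A)/2\pi$ for every $v\in I$. In particular the canonical period $\langle f,f\rangle/\eta_\emptyset(f)$ is $\sim\prod_v\Omega_v(A)/2\pi$.
\item[(b)] We have
\[
\frac{L(2,\Sym^2A)}{\pi^d\prod_{v\in I}\Omega_v(A)}\ \sim\ \#H^1_f(F,\mathrm{ad}^0A[p^\infty])\cdot\prod_{q\mid\n}\ord_q\mathfrak D .
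\]
\end{enumerate}
\end{cor}
\begin{proof}
(a) Take $B$ with $\Sigma(B)=\{v\}$. By Faltings' isogeny theorem, a correspondence identifies $M_B(f)$ with $H^1(A_v)$ in all realizations. With our normalizations, the Petersson norm of a holomorphic differential $\omega$ on the Shimura curve is $|\int\omega\wedge\overline\omega|/2\pi$, up to a power of $2$. The lattice $H^1(A_v,\Z_p)$ is self-dual. Since $A$ has good reduction above $p$, its image under $D^+$ is generated by $\omega_A$. The computation at the end of \S\ref{hodge} therefore gives $Q_{\{v\}}(f)\sim\Omega_v(A)/2\pi$. The second assertion is \eqref{factor}.

(b) By (a) and \eqref{RS}, the left side is $\sim\eta_\emptyset(f)$. Let $S$ be the set of all primes of $\n$. Tate's uniformization and Proposition \ref{free}(b) give $\eta_\emptyset(f)\sim\eta_S(f)\prod_q\ord_q\mathfrak D$.

Since $R_S$ is a complete intersection, $\eta_S(f)$ generates the Fitting ideal of its cotangent space at $f$. That space is dual to the Selmer group of the deformation problem. Above $p$, the Fontaine--Laffaille condition is the Bloch--Kato condition \cite[\S2.1]{DFG}. At $q\mid\n$, the Steinberg condition is the zero subgroup, by the local computation of \cite[\S4.2]{KO}. The Bloch--Kato condition there is also zero, since $H^0(F_q,\mathrm{ad}^0V_pA)=0$. So this Selmer group is $H^1_f(F,\mathrm{ad}^0A[p^\infty])\otimes_{\Z_p}\cO$, and (b) follows.
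\end{proof}

\end{document}
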